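\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Pq}{\mathbf P}
\newcommand{\Eq}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cl}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Continuity of Gaussian free field percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for all sufficiently large $d$, the level-set of the discrete Gaussian free field on $\Z^d$ has no infinite cluster at the critical level $h_*$. The percolation density $\theta$ is therefore continuous on $\R$. We also establish mean-field behavior: the susceptibility diverges like $(h-h_*)^{-1}$, the volume of the critical cluster has a tail of order $n^{-1/2}$, the triangle condition holds and $\theta(h)\leq C(h_*-h)$ for $h\leq h_*$. The proof uses no lace expansion.
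\end{abstract}

\section{Introduction}\label{sec:intro}

\textbf{Motivation and main results.} Let $\varphi$ be the Gaussian free field (GFF) on $\Z^d$, $d\geq3$. This is the centered Gaussian field whose covariance $g(x,y)$ is the expected number of visits to $y$ of a simple random walk started at $x$. For $h\in\R$, let $\Cl_o(h)$ be the cluster of the origin $o$ in $\{\varphi\geq h\}$. The \emph{percolation density}, the \emph{susceptibility} and the \emph{critical level} are
$$\theta(h):=\Pr[|\Cl_o(h)|=\infty],\qquad \chi(h):=\Ex[|\Cl_o(h)|1_{|\Cl_o(h)|<\infty}],\qquad h_*:=\sup\{h:\theta(h)>0\}.$$

Away from $h_*$ the model is well understood. Bricmont, Lebowitz \& Maes \cite{BLM}, Rodriguez \& Sznitman \cite{RS} and Drewitz, Pr\'evost \& Rodriguez \cite{DPR18} showed that $0<h_*<\infty$. Duminil-Copin, Goswami, Rodriguez \& Severo \cite{DGRS} proved that the transition is sharp. Panagiotis \& Severo \cite{PS} then proved that $\theta$, $\chi$ and many other cluster observables are analytic on $\R\setminus\{h_*\}$. So there is exactly one singularity, and it remains to determine its nature. The first question is whether $\theta$ jumps there.

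For Bernoulli percolation in high dimensions, Hara \& Slade \cite{HS} used the lace expansion to verify the triangle condition of Aizenman \& Newman \cite{AN}. This gives continuity and the mean-field exponents, see also \cite{BA,FH,HM}. Other routes to mean-field behavior were found recently \cite{DP,DMPS,BR}. In 2026 continuity was obtained in every dimension through a gluing inequality conjectured by Kozma \& Nitzan \cite{KN}; see \cite{Gou} for a proof and references.

None of these results applies to the GFF, whose correlations are not summable. Drewitz \& Rodriguez \cite{DR} proved that $\Pr[\varphi_o\geq h_*]=d^{-1+o(1)}$ as $d\to\infty$, and pointed out that the model lacks the BK inequality on which the lace expansion rests. Critical behavior is known for the GFF on regular trees \cite{CL}, and for the metric graph version of the model, which has exact formulas \cite{Lup,DPR23,CD}. For the discrete level-sets on $\Z^d$, Muirhead \cite{Mui} proved the near-critical lower bound $\theta(h)\geq c(h_*-h)^b$ for every $b>2(d-1)/(d-2)$. To our knowledge, $\theta(h_*)=0$ was not known in any dimension. We prove it when $d$ is large.

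\begin{theorem}\label{thm:main}
There exists $d_0$ such that $\theta(h_*)=0$ for every $d\geq d_0$. Moreover, there exists $C_d<\infty$ such that $\theta(h)\leq C_d(h_*-h)$ for every $h\leq h_*$.
\end{theorem}

For finite $X\subset\Z^d$, let $\Cl_X(h)$ be the union of the clusters that meet $X$. By Theorem~\ref{thm:main}, $\Cl_X(h_*)$ is a.s.\ finite, so it a.s.\ equals $\Cl_X(h)$ for all $h$ close enough to $h_*$. Dominated convergence and \cite[Theorem 1.1]{PS} give the following.

\begin{corollary}
Let $d\geq d_0$. For every finite $X$ and every bounded function $F$ of finite sets, $h\mapsto\Ex[F(\Cl_X(h))1_{|\Cl_X(h)|<\infty}]$ is continuous on $\R$ and analytic on $\R\setminus\{h_*\}$. In particular this holds for $\theta$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from the exact order of divergence of the susceptibility.

\begin{theorem}\label{thm:chi}
Let $d\geq d_0$. There exist $c_d,C_d\in(0,\infty)$ such that
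$$\frac{c_d}{h-h_*}\leq\chi(h)\leq\frac{C_d}{h-h_*}\qquad\text{for every }h\in(h_*,h_*+1].$$
Furthermore, the triangle condition holds: $u(x):=\Pr[x\in\Cl_o(h_*)]$ satisfies $u*u*u(o)<\infty$.
\end{theorem}

\begin{theorem}\label{thm:volume}
Let $d\geq d_0$. There exist $c_d,C_d\in(0,\infty)$ such that
$$c_dn^{-1/2}\leq\Pr[|\Cl_o(h_*)|\geq n]\leq C_dn^{-1/2}\qquad\text{for every }n\geq1.$$
\end{theorem}

In terms of critical exponents, $\gamma=1$, $\delta=2$ and $\beta\geq1$. We do not prove the matching linear lower bound on $\theta$. Our $d_0$ is very large, and continuity in low dimensions remains open.

\quad

\textbf{About the proof.} We write $\varphi=\eta+Z$, where $Z$ is an i.i.d.\ field independent of $\eta$; decompositions of this kind appear in \cite{RS,DGRS}. Given $\eta$, the level-set is an independent site percolation, so the BK inequality holds. The price is an environment with long-range correlations and with arbitrarily large supercritical regions. BK produces products of conditional connection probabilities, and we must average these over $\eta$ with a loss that does not grow as $h\downarrow h_*$. Three tools make this possible.

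The first is a decoupling inequality (Lemma~\ref{lem:decoupling}). Weighting the law of $\eta$ by a connection of bounded length raises an increasing observable by no more than a deterministic shift would. The shift is the Green potential of a measure whose mass is polynomial in the length. We show that such a shift increases the conditional susceptibility by at most a polynomial factor. The Gaussian Poincar\'e inequality then shows that the conditional susceptibility is close to its mean.

The second tool is an elementary convolution inequality for functions with the symmetries of $\Z^d$ (Lemma~\ref{lem:conv}). It shows that the $\ell^2$ norm of the averaged two-point function decreases by a factor $d^{-c}$ each time the length of the connection is quadrupled. It takes the place of the infrared bound.

The third tool deals with the possibility that the environment confines long connections to a thin tube, which a second moment does not exclude strongly enough. Such a tube needs many localized pieces, and each of them stays unlikely under the shift created by the previous ones (Lemma~\ref{lem:high}).

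These estimates are combined in a continuity argument of the type used in \cite{HS}. The differential inequality for the susceptibility then follows \cite{AN}. The passage to $\theta$ and to the volume tail uses the relative entropy method of Dewan \& Muirhead \cite{DM}, in the form given by Hutchcroft \cite{Hut}. The only earlier result on GFF percolation that we need for Theorems~\ref{thm:main}, \ref{thm:chi} and \ref{thm:volume} is that $\chi(h)<\infty$ for $h>h_*$, see \cite{DGRS} or \cite[Corollary 1.4]{PS}.

\quad

\textbf{Organization of the paper.} Section~\ref{sec:env} introduces the random environment, states the main estimate (Theorem~\ref{thm:tame}) and derives the results above from it. Section~\ref{sec:boot} contains the decoupling inequality and reduces Theorem~\ref{thm:tame} to three propositions. These are proved in Sections~\ref{sec:diagrams}, \ref{sec:conc} and \ref{sec:spread}.

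\section{Random environment and critical exponents}\label{sec:env}

The letters $c,C$ denote positive absolute constants that may change from line to line. We use one more absolute constant $A$, on which $c,C$ do not depend and which is large compared to them. Then $d$ is taken large in terms of $A$. Dependence on $A$ or $d$ is shown by a subscript. We set $L:=\log d$. We write $|u|_q$ for the $\ell^q(\Z^d)$ norm of a function and $\|X\|_k$ for the $L^k(\Pr)$ norm of a random variable. The graph ball of radius $n$ around $o$ is $\Lambda_n$, so that $|\Lambda_n|\leq d^{2n}$. Translation invariant kernels are identified with functions, and $\delta(x,y):=1_{x=y}$.

\subsection{A convolution inequality}

\begin{lemma}\label{lem:conv}
Let $u:\Z^d\to[0,\infty)$ be summable and invariant under permutations and sign changes of the coordinates, with $u(o)=0$. Then $|u*u|_2^2\leq\frac{54}{d}|u|_1^2|u|_2^2$.
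\end{lemma}
\begin{proof}
The left side is the sum of $u(x_1)u(x_2)u(x_3)u(x_4)$ over nonzero vectors with $x_1+\dots+x_4=0$. Take the scalar product of this equation with the longest $x_i$. It shows that one of the six pairs of vectors makes an angle with squared cosine at least $1/9$. For a fixed vector, the $u$-average of the squared cosine of its angle with a second vector is $1/d$, by symmetry. Hence such pairs have total weight at most $9|u|_1^2/d$. The sum over the two remaining vectors is at most $|u*u|_\infty\leq|u|_2^2$.
\end{proof}

Let $D$ be the step distribution of the simple random walk. Odd convolution powers of $D$ vanish at $o$, and $|D^{*n}|_2$ is nonincreasing in $n$. By Lemma~\ref{lem:conv} and induction, $|D^{*n}|_2\leq(54/d)^{k/2}$ for $n\geq2^k-1$. Since $|D^{*n}|_{3/2}\leq|D^{*n}|_2^{2/3}$, we obtain
\begin{equation}\label{eq:green}
|g-\delta|_{3/2}\leq Cd^{-1/3}.
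\end{equation}

\subsection{Percolation in the environment}

Let $K:=g-\frac13\delta$. The entries of $K$ are nonnegative and $|K|_2\leq|K|_{3/2}\leq1$. As $\widehat g=(1-\widehat D)^{-1}\geq\frac12$, we have $K\geq\frac16\delta$ as a quadratic form. So $\varphi=\eta+Z$, where $\eta$ is centered Gaussian with covariance $K$ and $Z$ is an independent i.i.d.\ field with law $\mathcal N(0,\frac13)$.

Let $p=p(h):=\Pr[\varphi_o\geq h]$ and define $h_0$ by $p(h_0)=1/d$. We work with three parameters: a level $h\geq h_0$, a thinning parameter $t\in[0,1]$ and a cutoff $R\in\{1,2,\dots,\infty\}$. Put $\psi(a):=\Pr[a+Z_o\geq h]$. Given $\eta$, let $\Pq$ be the site percolation in which each $x$ is open independently with probability
$$\pi_x:=t\psi(\eta_x).$$
For $t=1$ this is the conditional law of $\{\varphi\geq h\}$.

A \emph{path} is always self-avoiding, nearest-neighbor, and of length between $1$ and $R$. It is \emph{open} if all its vertices \emph{other than its endpoints} are open. For a set $I$ of lengths, let
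$$\tau_I(x,y):=\Pq[\text{some open path with length in $I$ joins $x$ to $y$}].$$
This is a nondecreasing function of $\eta$, and $\tau_I(x,x)=0$. We write $\tau:=\tau_{[1,\infty)}$ and, for dyadic $r\in\{1,2,4,\dots\}$, $\tau_r:=\tau_{[r,2r)}$. Our main objects are
$$G(x):=\sum_y\tau(x,y),\qquad G_s(x):=\sum_y\tau_{[1,s]}(x,y),\qquad B_r(x):=|\tau_r(x,\cdot)|_2,\qquad m:=\Ex[G(o)].$$
We drop the argument $x$ when it is $o$. Note that $G\geq2d$.

Let $\Pi$ be the sum over $x,y$ of the $\Pq$-probability that $o$ is pivotal for the existence of an open path from $x$ to $y$. By BK, $\Pi\leq G^2$. For $R<\infty$, Russo's formula and translation invariance give
\begin{equation}\label{eq:russo}
\partial_tm=\Ex[\psi(\eta_o)\Pi],\qquad-\partial_hm=t\,\Ex[\psi'(\eta_o)\Pi].
\end{equation}
Since $\psi,\psi'\leq1$, dominated convergence extends \eqref{eq:russo}, in integrated form, to $R=\infty$ on any compact parameter interval where $\Ex[G^2]$ is bounded.

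\begin{definition}
The parameters $(h,t,R)$ are \emph{tame} if $\Ex[G_s]\leq50ds$ for every integer $s\geq1$.
\end{definition}

Tameness is preserved when $h$ increases or when $t$ or $R$ decreases. Let
$$w(r):=(d^{1/400}/r)^A.$$

\begin{theorem}[Mean-field estimates]\label{thm:tame}
Assume that $(h,t,R)$ is tame. Then:
\begin{enumerate}
\item[(i)] $\|B_r\|_2\leq w(r)$ for every dyadic $r$;
\item[(ii)] if $m<\infty$, then $\|G-m\|_4\leq d^{-c}m$;
\item[(iii)] if $m<\infty$ and $R=\infty$, then $|\Ex[\psi(\eta_o)\Pi]-pm^2|\leq d^{-1-c}m^2$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the main results}

We take Theorem~\ref{thm:tame} for granted in this subsection.

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
For $t=1$ and $R=\infty$ we have $\Eq|\Cl_o|\leq1+G$ and $G\leq2d(1+\sum_{x\sim o}\Eq|\Cl_x|)$. So $m$ is finite for $h>h_*$ and infinite for $h<h_*$. Since $\chi\geq p$ above $h_*$, it is also comparable to $\chi$ for $h\in(h_*,h_*+1]$.

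\emph{Step 1: subcritical parameters are tame.} Fix $h>\max(h_*,h_0)$ and $R=\infty$. The function $\Gamma(t):=\sup_s\Ex[G_s]/(ds)$ is continuous on $[0,1]$ because $\Ex[G_s]\leq m(1)<\infty$, and $\Gamma(0)=2$. Suppose that $\Gamma(t)\leq50$. By \eqref{eq:russo} and Theorem~\ref{thm:tame}, the derivative of $1/m$ on $[0,t]$ is within $d^{-1-c}$ of $-p$. As $m(0)=2d$,
\begin{equation}\label{eq:inverse}
\Big|\frac1{m(t)}-\frac1{2d}+pt\Big|\leq d^{-1-c}.
\end{equation}
If $pt\leq\frac1{4d}$, then $m(t)\leq5d$. Otherwise $1/m(t')\geq\frac p2(t-t')$ for $t'<t$. For $t'=ts/(s+1)$ this gives $m(t')\leq16ds$. As in \cite{Sap}, an open path of length at most $s$ survives the thinning from $t$ to $t'$ with probability at least $(t'/t)^s\geq1/e$. Hence $\Ex[G_s]\leq16e\,ds$ at parameter $t$. In both cases $\Gamma(t)\leq44$. By continuity $\Gamma(1)\leq44$, and \eqref{eq:inverse} holds for $t=1$.

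From now on $t=1$. Letting $h\downarrow\max(h_*,h_0)$ in \eqref{eq:inverse} shows that $p<1/d$ at that level, so $h_*>h_0$. By continuity of $\Ex[G_s]$ in $h$, we have $\Ex[G_s]\leq44ds$ for all $s$ at $h_*$ too.

\emph{Step 2: divergence at $h_*$.} Suppose that $m_*:=\lim_{h\downarrow h_*}m$ is finite. Choose $0<\eps<\min(h_*-h_0,1/(4m_*))$ such that $\Ex[G_s]\leq45ds$ at level $h_*-\eps$ for all $s\leq m_*$. Fix $R<\infty$, and suppose that $(h,1,R)$ is tame for some $h\in[h_*-\eps,h_*]$. On $[h,h_*]$ we then have $-\partial_hm\leq\Ex[G^2]\leq2m^2$, so that $m\leq2m_*$ at level $h$. Thus $\Ex[G_s]\leq45ds$ for all $s$. By continuity in $h$, $(h_*-\eps,1,R)$ is tame and $m\leq2m_*$ there. Letting $R\to\infty$ contradicts $\theta(h_*-\eps)>0$. Therefore $m_*=\infty$, and \eqref{eq:inverse} yields $p(h_*)>\frac1{3d}$.

\emph{Step 3: integration.} Let $R=\infty$ and let $h>h_*$ satisfy $p(h)\geq\frac1{4d}$. For each $T$ there is $c_T>0$ such that $\psi'\geq c_T\psi$ on $(-\infty,T]$, uniformly in $h\geq0$. By Theorem~\ref{thm:tame},
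$$2m^2\geq-\partial_hm\geq c_T\big(\Ex[\psi(\eta_o)\Pi]-\Pr[\eta_o>T]^{1/2}\|G\|_4^2\big)\geq c_dm^2$$
if $T=T(d)$ is large. Integrating from $h_*$ gives the bounds on $\chi$ near $h_*$. They extend to $(h_*,h_*+1]$ by monotonicity.

Finally, $(h_*,1,\infty)$ is tame, so $|\Ex\tau_r(o,\cdot)|_{3/2}\leq(100dr)^{1/3}w(r)^{2/3}$. This is summable over dyadic $r$. Hence $u\in\ell^{3/2}$, and $u*u*u(o)\leq|u|_{3/2}^3$ by Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:volume}]
Let $h<h'$ with $h'>h_*$, and condition on $\eta$. Explore the cluster of $o$ one vertex at a time, until it is exhausted or $n$ of its vertices have been found. At most $1+2d|\Cl_o|$ vertices are revealed. The state of a vertex is a function of a Gaussian variable of variance $\frac13$. So its law at level $h'$ has relative entropy at most $\frac32(h'-h)^2$ with respect to its law at level $h$. By the chain rule, the two laws of the exploration have relative entropy at most $\frac32(h'-h)^2(1+2d\,\Eq|\Cl_o(h')|)$. If an event has probabilities $q$ and $q'$ under two laws, their relative entropy is at least $(\sqrt q-\sqrt{q'})^2\geq q/2-q'$. Averaging over $\eta$, we get
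$$\Pr[|\Cl_o(h)|\geq n]\leq\frac{2\chi(h')}n+3(h'-h)^2(1+2d\chi(h')).$$
Take $h=h_*-\eps$, $h'=h_*+\eps$ with $\eps\in(0,1]$ and let $n\to\infty$. This gives $\theta(h_*-\eps)\leq C_d\eps$, which proves Theorem~\ref{thm:main}. The choice $h=h_*$, $h'=h_*+n^{-1/2}$ gives the upper bound in Theorem~\ref{thm:volume}.

For the lower bound, let $h\in(h_*,h_*+1]$. The tree-graph inequality \cite{AN} under $\Pq$ gives $\Eq|\Cl_o|^2\leq\sum_z(\delta+\tau)(o,z)(1+G(z))^2$. By translation invariance and Theorem~\ref{thm:tame}(ii), $\Ex|\Cl_o(h)|^2\leq\Ex(1+G)^3\leq C_d\chi(h)^3$. Splitting according to whether $|\Cl_o(h)|<n$, and using the upper bound just proved,
$$\chi(h)\leq C_d\sqrt n+\big(C_d\chi(h)^3\,\Pr[|\Cl_o(h_*)|\geq n]\big)^{1/2}.$$
Take $h=h_*+c_dn^{-1/2}$, with $c_d$ so small that the first term is at most $\chi(h)/2$. The lower bound follows from Theorem~\ref{thm:chi}.
\end{proof}

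\section{Mean-field estimates for tame parameters}\label{sec:boot}

From here on the parameters are tame and, unless stated otherwise, $R<\infty$. The variables $G$ and $B_r$ are then bounded smooth functions of finitely many coordinates of $\eta$. The scales $r,s$ are dyadic.

\subsection{Shifts and decoupling}

For a function $X$ of $\eta$ and a deterministic $f:\Z^d\to\R$, write $X^f:=X(\eta+f)$. Since $K\geq\frac16\delta$, the Cameron--Martin formula and H\"older's inequality give
\begin{equation}\label{eq:CM}
\|X^f\|_k\leq e^3\|X\|_{jk}\qquad\text{whenever }j\geq\max(2,1+|f|_2^2).
\end{equation}
The letter $\mu$ always denotes a nonnegative function of finite support. Note that $K\mu\geq0$ and $|K\mu|_2\leq|K\mu|_{3/2}\leq|\mu|_1$. For $n\geq1$, let
$$M_{X,k}(n):=\sup_{|\mu|_1\leq n}\|X^{K\mu}\|_k.$$

\begin{definition}
A function $Y$ of finitely many coordinates of $\eta$ has \emph{degree} $n$ if it is a finite sum of terms $e^{\langle\mu,\eta\rangle}Y'(\eta)$, where $|\mu|_1\leq n$ and $Y'$ is nonnegative and nonincreasing.
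\end{definition}

Sums and shifts preserve the degree, and degrees add under products. If $Y$ has degree $n$, then adding the constant $1/n$ to $\eta$ multiplies $Y$ by at most $e$.

\begin{lemma}[Decoupling]\label{lem:decoupling}
Let $Y$ have degree $n$ and let $X\geq0$ be a nondecreasing function of finitely many coordinates. Then $\Ex[YX^k]\leq\Ex[Y]\,M_{X,k}(n)^k$ for $k\geq1$. If $Y$ consists of a single term $e^{\langle\mu,\eta\rangle}Y'$, then $\Ex[YX]\leq\Ex[Y]\,\Ex[X^{K\mu}]$.
\end{lemma}
\begin{proof}
It suffices to prove the second claim. Gaussian vectors with nonnegative covariances are positively associated \cite{Pit}. Using this between two applications of the Cameron--Martin formula,
\[\Ex[YX]=\Ex[e^{\langle\mu,\eta\rangle}]\,\Ex[(Y'X)^{K\mu}]\leq\Ex[e^{\langle\mu,\eta\rangle}]\,\Ex[(Y')^{K\mu}]\,\Ex[X^{K\mu}]=\Ex[Y]\,\Ex[X^{K\mu}].\qedhere\]
\end{proof}

To apply the lemma, we bound $\psi$ away from zero. For $\eps\leq\frac12$, the Gaussian tail estimate gives $(\log\psi)'\leq C\sqrt{\log(1/\eps)}$ on $\{\psi\geq\eps\}$. So $e^{-\lambda a}(\psi(a)\vee\eps)$ is nonincreasing in $a$ whenever $\lambda\geq C\sqrt{\log(1/\eps)}$. Define
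$$\rho_x:=\psi(\eta_x)\vee d^{-1},\qquad f_o:=LK(o,\cdot).$$
Then $\rho_x$ has degree $L$, $\Ex[\rho_x]\leq2/d$ and $\psi'(\eta_x)\leq L\rho_x$. For $X$ as in Lemma~\ref{lem:decoupling},
\begin{equation}\label{eq:onesite}
\Ex[\psi(\eta_o)X]\leq\Ex[(\psi(\eta_o)\vee d^{-2})X]\leq(p+d^{-2})\,\Ex[X^{f_o}].
\end{equation}

Let $\tilde\tau_s$ and $\sigma_s$ be the kernels $\tau_{[s,2s)}$ and $\tau_{[1,2s]}$ computed with $\tilde\pi_x:=t(\psi(\eta_x)\vee d^{-40s})$ in place of $\pi_x$. They are nondecreasing in $\eta$, and $0\leq\tilde\tau_s-\tau_s\leq d^{-36s}$ pointwise. In particular
\begin{equation}\label{eq:tilde}
|\tilde\tau_s(o,\cdot)|_2\leq B_s+d^{-30s}.
\end{equation}
\emph{The entries of $\tilde\tau_s$ and $\sigma_s$ have degree $Ls^2$.} Indeed, order the admissible paths and decompose according to the first open one, $\gamma$. Its term is a product of two factors. One is the product of $\tilde\pi$ over the interior of $\gamma$, which has degree $Cs\sqrt{sL}\leq Ls^2$. The other is the probability that no earlier path is open once $\gamma$ is forced to be open, which is nonincreasing in $\eta$.

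As a first application we bound all moments of
$$F_s(x):=\sum_y\sigma_s(x,y)\rho_y,\qquad H_s:=\max_{x\in\Lambda_{4s}}\sum_y\sigma_s(x,y).$$
Note that $B_s\leq H_s$. By Schur's test, $H_s$ also bounds the norm of $\sigma_s$ as an operator on $\ell^2(\Lambda_{4s})$.

\begin{lemma}\label{lem:volume}
For all $k,s\geq1$, we have $\|F_s\|_k\leq(Lks)^C$ and $\|H_s\|_k\leq d(Lks)^C$.
\end{lemma}
\begin{proof}
Let $f=K\mu$ with $|\mu|_1\leq n$, and let $N:=\{o\}\cup\{f>1/(Ls^2)\}$. Then $|N|\leq1+(Ls^2n)^2$. Cut a path from $o$ to $y$ at its last vertex in $N\setminus\{y\}$. On the interior of the remainder, the shift is at most the inverse of the degree. Hence
$$\sigma_s^f(o,y)\leq e\sum_{v\in N}\sigma_s(v,y),\qquad F_s^f(o)\leq|N|+e^2\sum_{v\in N}F_s(v).$$
By tameness, $\Ex\sum_y\sigma_s(o,y)\leq101ds$. Translation invariance, Lemma~\ref{lem:decoupling} and the first bound give $\Ex[F_s]=\Ex[\rho_o\sum_y\sigma_s(o,y)]\leq(Ls)^C$. For an integer $k$, $F_s^{k-1}$ has degree $2kLs^2$. So Lemma~\ref{lem:decoupling} and the second bound give $\Ex[F_s^k]\leq(Lks)^C\,\Ex[F_s^{k-1}]$, and the first claim follows by induction. For the second, note that $H_s\leq d\max_{\Lambda_{4s}}F_s$. The $L^j$ norm of this maximum is at most $e\|F_s\|_j$ when $j\geq8sL\geq\log|\Lambda_{4s}|$.
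\end{proof}

\subsection{The bootstrap}

\begin{definition}
Tame parameters with $R<\infty$ are \emph{spread} if $\|B_r\|_2\leq2w(r)$ for every $r$.
\end{definition}

This property is preserved when $R$ decreases. We need the triangle diagram whose longest side has length of order $s$:
\begin{align*}
\nabla_s(a,b):=\rho_o\rho_a\rho_b\big[&\tilde\tau_s(o,a)(\delta+\sigma_s)(a,b)\sigma_s(b,o)+\sigma_s(o,a)\tilde\tau_s(a,b)\sigma_s(b,o)\\
&+\sigma_s(o,a)(\delta+\sigma_s)(a,b)\tilde\tau_s(b,o)\big].
\end{align*}
It has degree $6Ls^2$, and
\begin{equation}\label{eq:triangle}
\rho_o\rho_a\rho_b\,\tau(o,a)(\delta+\tau)(a,b)\tau(b,o)\leq\sum_s\nabla_s(a,b).
\end{equation}

\begin{proposition}[Decay of diagrams]\label{prop:diagram}
For spread parameters and every $s$, we have $\Ex\sum_{a,b}\nabla_s(a,b)\leq d^{-1-c}s^{-A/4}$.
\end{proposition}

\begin{proposition}[Concentration]\label{prop:conc}
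For spread parameters, $\|G-m\|_4+\|G^{f_o}-m\|_4\leq d^{-c}m$, and $M_{G,4}(n)\leq5n^6m$ for every $n\geq1$.
\end{proposition}

\begin{proposition}[Spreading]\label{prop:spread}
For spread parameters, $\|B_r\|_2\leq w(r)$ for every $r$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $R<\infty$. The quantity $\max_r\|B_r\|_2/w(r)$ is continuous in the thinning parameter. When that parameter is $0$ it is at most $1$, since then $B_1=\sqrt{2d}$ and $B_r=0$ for $r\geq2$. By Proposition~\ref{prop:spread}, it takes no value in $(1,2]$ on $[0,t]$. This proves (i) and shows that the parameters are spread. So (ii) follows from Proposition~\ref{prop:conc}. Both claims extend to $R=\infty$ by monotone convergence.

Now let $R=\infty$ and $m<\infty$. By \eqref{eq:onesite}, Proposition~\ref{prop:conc} and monotone convergence, $\Ex[\psi(\eta_o)G^2]\leq(p+d^{-1-c})m^2$. This is the upper bound in (iii).

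For the lower bound, fix $x\neq o$. Let $E_x$ be the event that an open path joins $x$ to $o$. Let $\mathcal K_x$ consist of $x$ and of all vertices joined to $x$ by an open path avoiding $o$. Given $\mathcal K_x$ and the states of its vertices, $E_x$ is determined and the other states have their original law. If $E_x$ occurs and some open path from $o$ to $y$ avoids $\mathcal K_x$, then $o$ is pivotal for the connection of $x$ to $y$. By BK, the expected number of $y$ reached from $o$ by an open path containing a given $b\neq o$ is at most
$$\tau(o,b)(1+\pi_bG(b))\leq2\tau(o,b)\rho_bG(b).$$
Consequently
$$\Pi\geq G^2-2\sum_{x,b}\Pq[E_x,\ b\in\mathcal K_x]\,\tau(o,b)\rho_bG(b).$$
On the event in this sum, take an open path $\gamma$ from $o$ to $x$. Take also an open path from $x$ to $b$ avoiding $o$ (reduced to a point if $b=x$), and let $a$ be its last vertex on $\gamma$. By BK again,
$$\sum_x\Pq[E_x,\ b\in\mathcal K_x]\leq2\sum_a\tau(o,a)\rho_aG(a)(\delta+\tau)(a,b).$$
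Positive association gives $\Ex[\psi(\eta_o)G^2]\geq pm^2$. Therefore $pm^2-\Ex[\psi(\eta_o)\Pi]$ is at most
$$2\,\Ex\sum_{a,b}\rho_o\rho_a\rho_b\,\tau(o,a)(\delta+\tau)(a,b)\tau(b,o)\big(G(a)^2+G(b)^2\big).$$
This expression is the increasing limit of its versions with $R<\infty$. By \eqref{eq:triangle}, Lemma~\ref{lem:decoupling} and Propositions~\ref{prop:diagram} and \ref{prop:conc}, each of those is at most $\sum_sd^{-1-c}s^{-A/4}(Ls)^Cm^2\leq d^{-1-c/2}m^2$.
\end{proof}

\section{Decay of diagrams}\label{sec:diagrams}

In the rest of the paper the parameters are spread. Short diagrams will be bounded by counting, and long ones by the assumption on $B_s$.

\begin{proof}[Proof of Proposition~\ref{prop:diagram}]
Suppose first that $s\geq d^{1/200}$, so that $w(s)\leq s^{-A/2}$. In each term of $\nabla_s$, use translation invariance to move an endpoint of the side $\tilde\tau_s$ to $o$. Bound that side by its $\ell^2$ norm and sum over the other two. By \eqref{eq:tilde} and Lemma~\ref{lem:volume},
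$$\Ex\sum_{a,b}\nabla_s(a,b)\leq6\,\Ex[|\tilde\tau_s(o,\cdot)|_2H_s^2]\leq s^{C-A/2}\leq d^{-2}s^{-A/4}.$$

Suppose now that $s<d^{1/200}$. Let $W$ be a set of at most $6s$ vertices. By \eqref{eq:green}, the eigenvalues of the restriction of $K$ to $W$ are within $d^{-1/4}$ of $\frac23$. So the density of $(\eta_x)_{x\in W}$ is at most twice that of i.i.d.\ copies of $\xi\sim\mathcal N(0,\frac23+d^{-1/4})$. Since $h\geq h_0$ and $h_0^2\sim2\log d$, we have $\Ex[\psi(\xi)]\leq2/d$. Moreover, with $Z,Z'$ independent of law $\mathcal N(0,\frac13)$,
$$\Ex[\psi(\xi)^2]\leq\Pr[2\xi+Z+Z'\geq2h_0]\leq d^{-6/5+o(1)}.$$
Consider a product of factors $\rho_x$ that involves $V\leq6s$ distinct vertices, $V'$ of which appear more than once. By the above, its expectation is at most $2\cdot3^Vd^{-V-V'/6}$.

Expand each side of $\nabla_s$ by a union bound over paths, and use $\tilde\pi\leq\rho$. Each term corresponds to a closed walk from $o$ of some length $n\in[s,6s]$, with the visits to $a$ and $b$ marked. Its weight is a product of $\ell$ factors $\rho$, where $\ell=n+1$ if $a=b$ and $\ell=n\geq4$ otherwise. No vertex appears more than three times, so $\ell\leq V+2V'$.

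Let $j$ be the number of steps of the walk that use a coordinate for the first time. Each such step reaches a new vertex, so $j\leq V-1$. The walk is closed, so $j\leq n/2$. Therefore
$$V-1-j+\tfrac16V'\geq\tfrac1{12}(V-1-j+2V')\geq\tfrac1{12}(\ell-1-\tfrac n2)\geq\tfrac n{48}.$$
For given $n$ and $j$ there are at most $2^n(2d)^j(2n)^n$ walks. As $n\leq6d^{1/200}$, we conclude that
\[\Ex\sum_{a,b}\nabla_s(a,b)\leq d^{-1}\sum_{n=s}^{6s}(Cnd^{-1/48})^n\leq d^{-1-s/100}\leq d^{-1-1/200}s^{-A}.\qedhere\]
\end{proof}

We write $\eps_s$ for any quantity of the form $d^{-c}s^{-cA}$. Since $A$ and $d$ are large, $(Ls)^C\eps_s^c$ is bounded by another such quantity, and $\sum_s\eps_s\leq d^{-c}$. Define
$$\alpha_s(x,y):=\tilde\tau_s(x,y)\rho_y,$$
which has degree $2Ls^2$. As $\rho_o\geq1/d$, the terms $a=b$ in Proposition~\ref{prop:diagram} give
\begin{equation}\label{eq:bubble2}
\Ex|\alpha_s(o,\cdot)|_2^2\leq d^{-c}s^{-A/4}.
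\end{equation}
We also have $|\alpha_s(o,\cdot)|_2\leq|\alpha_s(o,\cdot)|_1\leq F_s$. By Cauchy--Schwarz and Lemma~\ref{lem:volume},
\begin{equation}\label{eq:bubble8}
\big\||\alpha_s(o,\cdot)|_2\big\|_8\leq\eps_s.
\end{equation}

Interpolation of this kind is useless for very high moments of $B_r$. The next lemma bounds them by a different argument.

\begin{lemma}\label{lem:high}
If $r\geq(2L)^{20}$ and $1\leq k\leq r^{1/20}$, then $\|B_r\|_k\leq d^2r^{-A/200}$.
\end{lemma}
\begin{proof}
Let $\ell$ be the dyadic number with $\ell\leq r^{1/20}<2\ell$, so that $\ell\geq L$. For $S\subset\Lambda_{2r}$, let $\tau^S(v,z)$ be the $\Pq$-probability that $v$ is joined to $z$ by an open path of length $\ell$ with interior in $\Lambda_{2r}\setminus S$. Set $\lambda:=d^2\ell^{18-A/4}$. We call $S$ \emph{good} if
$$o\in S,\qquad|S|\leq\ell^{17},\qquad|\tau^S(v,\cdot)|_2^2\leq\lambda\quad\text{for every }v\in S.$$
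Let $\mathcal B$ be the event that there is no good set. It is increasing in $\eta$. We claim that $\Pr[\mathcal B]\leq e^{-\ell^2}$.

The variable $U(v):=|\tilde\tau_\ell(v,\cdot)|_2^2$ has degree $n:=2\ell^3$, and $\Ex[U(v)]\leq d^2\ell^{-A/4}$ by \eqref{eq:bubble2}. Let
$$\kappa_j:=\sup_{|\mu|_1\leq jn}\Pr[\eta+K\mu\in\mathcal B].$$
Fix $j<\ell^2$ and $|\mu|_1\leq jn$. Let $S:=\{o\}\cup\{x\in\Lambda_{2r}:K\mu(x)>1/n\}$, so that $|S|\leq1+(jn^2)^2\leq\ell^{17}$. Off $S$ the shift is at most $1/n$. Hence, in the environment $\eta+K\mu$, the quantity $|\tau^S(v,\cdot)|_2^2$ is at most $eU(v)$, where $U(v)$ is evaluated at $\eta$. If $\eta+K\mu\in\mathcal B$, then $S$ is not good for $\eta+K\mu$, and so $e\sum_{v\in S}U(v)>\lambda$. By Lemma~\ref{lem:decoupling},
$$\Pr[\eta+K\mu\in\mathcal B]\leq\frac e\lambda\sum_{v\in S}\Ex[U(v)1_{\eta+K\mu\in\mathcal B}]\leq\frac e\ell\,\kappa_{j+1}.$$
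Thus $\kappa_j\leq e^{-1}\kappa_{j+1}$ for $j<\ell^2$, which proves the claim.

Suppose that a good set $S$ exists. A path from $o$ visits $S$ at most $|S|$ times, and $r\geq|S|(\ell+2)$. So if the path has length at least $r$, one of its visits to $S$ is followed by $\ell+1$ consecutive vertices outside $S$. By BK,
$$\tau_r(o,y)\leq\sum_{v\in S}\sum_{z\in\Lambda_{2r}}\tau^S(v,z)\sigma_r(z,y),$$
whence $B_r\leq\ell^{17}\lambda^{1/2}H_r$. On $\mathcal B$ we use $B_r\leq H_r$. Since $k\leq2\ell$, Lemma~\ref{lem:volume} gives
\[\|B_r\|_k\leq\|H_r\|_{2k}\big(d\ell^{26-A/8}+e^{-\ell/4}\big)\leq d^2r^{-A/200}.\qedhere\]
\end{proof}

\section{Concentration of the susceptibility}\label{sec:conc}

We first describe the effect of a shift $f\geq0$ on connections. Couple the percolations in the environments $\eta$ and $\eta+f$ monotonically and independently over vertices. Call a vertex \emph{added} if it is open only in the second one. A path that is open only in the second percolation has a last added interior vertex $v$, and its part after $v$ is open in the first percolation. Set
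$$q(v):=\tau^f(o,v)(\pi_v^f-\pi_v).$$
The BK inequality, in Reimer's form \cite{Rei} for finite product spaces, gives
\begin{equation}\label{eq:Gshift}
0\leq G^f(o)-G(o)\leq\sum_vq(v)G(v).
\end{equation}

Let $N\ni o$ be a finite set such that $f':=f1_{N^c}$ satisfies $|f'|_2\leq1$. We will use two choices:
\begin{enumerate}
\item[(a)] $f=K\mu$ with $|\mu|_1\leq n$, and $N=\{o\}\cup\{f>n^{-3}\}$. Since $|f|_{3/2}\leq n$, we have $|f'|_2\leq1$ and $|N|\leq2n^6$.
\item[(b)] $f=f_o$ and $N=\{o\}$. Here $|f'|_2\leq CLd^{-1/3}$ by \eqref{eq:green}.
\end{enumerate}
We have $q(o)=0$ and $q\leq1$. For $v\notin N$, we have $\pi_v^f-\pi_v\leq Lf'(v)\rho_v^{f'}$, and cutting at the last visit to $N$ gives $\tau^f(o,v)\leq\sum_{x\in N}\tau^{f'}(x,v)$. So for every field $X\geq0$,
\begin{equation}\label{eq:q}
\sum_vq(v)X(v)\leq\sum_{v\in N\setminus\{o\}}X(v)+L\sum_{x\in N}\sum_{s\leq R}|\alpha_s^{f'}(x,\cdot)|_2\,|f'X|_2.
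\end{equation}
Let $X$ be $G$ or $B_r$, and let $k\in\{2,4\}$. By Jensen's inequality, $|f'X|_2^k\leq\sum_vf'(v)^2X(v)^k$. The variable $|\alpha_s^{f'}(x,\cdot)|_2^k$ has degree $8Ls^2$. Therefore Lemma~\ref{lem:decoupling}, \eqref{eq:CM} and \eqref{eq:bubble8} give
\begin{equation}\label{eq:qterm}
\big\||\alpha_s^{f'}(x,\cdot)|_2\,|f'X|_2\big\|_k\leq\eps_sM_{X,k}(8Ls^2).
\end{equation}

Next we prepare the use of the Gaussian Poincar\'e inequality \cite{Pis}. With $|u|_K^2:=\langle u,Ku\rangle$, it states that $\|X-\Ex X\|_k\leq C\||\nabla X|_K\|_k$ for $k\in\{2,4\}$ and smooth $X$, where $\nabla X$ is the gradient in $\eta$. The norm $|\cdot|_K$ is monotone on nonnegative functions. Define
$$Y_s(x,v):=\alpha_s(x,v)\sum_{v'}K(v,v')\alpha_s(x,v'),$$
which has degree $4Ls^2$. For any field $X$ we have $2X(v)X(v')\leq X(v)^2+X(v')^2$. Also $\sum_vY_s(o,v)\leq F_s|\alpha_s(o,\cdot)|_2$, because $|K|_2\leq1$. Hence
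\begin{equation}\label{eq:Y}
|\alpha_s(o,\cdot)X|_K^2\leq\sum_vY_s(o,v)X(v)^2,\qquad\Big\|\sum_vY_s(o,v)\Big\|_2\leq\eps_s.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
Write $M:=M_{G,4}$ and $\Sigma:=L\sum_{s\leq R}\eps_sM(8Ls^2)$, with $\eps_s$ from \eqref{eq:qterm}. This is finite because $G$ is bounded. With choice (a), the bounds \eqref{eq:Gshift}--\eqref{eq:qterm} give
$$M(n)\leq2n^6(\|G\|_4+\Sigma).$$
Inserting this in the definition of $\Sigma$ yields $\Sigma\leq d^{-c}(\|G\|_4+\Sigma)$. Thus $\Sigma\leq d^{-c}\|G\|_4$ and $M(n)\leq4n^6\|G\|_4$. With choice (b), the same bounds give $\|G^{f_o}-G\|_4\leq\Sigma$.

By Russo's formula and BK, $0\leq\partial G(o)/\partial\eta_v\leq L\sum_s\alpha_s(o,v)G(v)$. By \eqref{eq:Y} and Lemma~\ref{lem:decoupling},
$$\Ex|\alpha_s(o,\cdot)G|_K^4\leq\sum_{v,v'}\Ex[Y_s(o,v)Y_s(o,v')G(v)^4]\leq\eps_s^2M(8Ls^2)^4.$$
The Poincar\'e inequality now gives
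$$\|G-m\|_4\leq CL\sum_s\eps_s^{1/2}M(8Ls^2)\leq d^{-c}\|G\|_4.$$
In particular $\|G\|_4\leq\frac54m$, and all the claims follow.
\end{proof}

\section{Spreading of long connections}\label{sec:spread}

We now run the argument of Section~\ref{sec:conc} for the function $\tau_r(o,\cdot)$. The new difficulty is that cutting a path at an added vertex may remove most of its length. We control this with Lemma~\ref{lem:high}.

\begin{lemma}\label{lem:fluct}
For $r\geq d^{1/1000}$,
$$\big\||\tau_r^{f_o}(o,\cdot)-\tau_r(o,\cdot)|_2\big\|_2+\big\||\tau_r(o,\cdot)-\Ex\tau_r(o,\cdot)|_2\big\|_2\leq d^{-c}w(r).$$
\end{lemma}

We first show how this lemma combines with Lemma~\ref{lem:conv} to close the bootstrap.

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
If $r\leq d^{1/800}$, then $\|B_r\|_2\leq d(Lr)^C\leq d^{A/800}\leq w(r)$ by Lemma~\ref{lem:volume}. Let $r>d^{1/800}$ and put
$$\tau':=\tau_{r/4}+\tau_{r/2}+\tau_r,\qquad u:=(\tau')^{f_o}(o,\cdot),\qquad\bar u:=\Ex\tau'(o,\cdot).$$
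A path with length in $[r,2r)$ has at least $r/2$ vertices that split it into two parts of length at least $r/4$. By BK, translation invariance and \eqref{eq:onesite},
$$\Ex\tau_r(o,y)\leq\frac2r\sum_z\Ex[\tau'(o,z)\pi_z\tau'(z,y)]\leq\frac4{rd}\,\Ex\sum_xu(x)u(x+y).$$
Since $\bar u$ is even, Young's inequality gives
$$|\Ex\tau_r(o,\cdot)|_2\leq\frac4{rd}\Big(|\bar u*\bar u|_2+\Ex\big[|u-\bar u|_2(|u|_1+|\bar u|_1)\big]\Big).$$
By tameness and Proposition~\ref{prop:conc}, applied with cutoff $\min(2r,R)$, both $|\bar u|_1$ and $\||u|_1\|_2$ are at most $Cdr$. We have $|\bar u|_2\leq C_Aw(r)$ because the parameters are spread, and $\||u-\bar u|_2\|_2\leq C_Ad^{-c}w(r)$ by Lemma~\ref{lem:fluct}. Finally, Lemma~\ref{lem:conv} applies to $\bar u$. Altogether
$$|\Ex\tau_r(o,\cdot)|_2\leq C_A(d^{-1/2}+d^{-c})w(r).$$
One more use of Lemma~\ref{lem:fluct} gives $\|B_r\|_2\leq w(r)$.
\end{proof}

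\begin{proof}[Proof of Lemma~\ref{lem:fluct}]
Let
$$W(n,r):=n^6w(r)\max(1,n^{200}/r)^{2A},$$
and let $\mathcal M\geq1$ be the smallest number such that $M_{B_r,2}(n)\leq\mathcal MW(n,r)$ for all $n\geq1$ and all $r$. It is finite because $R<\infty$. We will show that $\mathcal M\leq C_A$. By \eqref{eq:CM} and Lemma~\ref{lem:volume},
\begin{equation}\label{eq:crude}
M_{B_r,4}(n)\leq d(Lnr)^C.
\end{equation}
If $n\geq r^{1/100}$, then $W(n,r)\geq d^{A/400}n^{100A}$. If $n<r^{1/100}$ and $r<d^{1/1000}$, then $W(n,r)\geq d^{A/800}$. In both cases \eqref{eq:crude} gives $M_{B_r,2}(n)\leq W(n,r)$. So only the range $r\geq d^{1/1000}$, $n\leq r^{1/100}$ needs attention.

\emph{Step 1: two weighted bounds.} Let $r\geq d^{1/1200}$ and $k:=\lceil A\log r\rceil$. We claim that for all $s$, all $x$ and all $f'\geq0$ with $|f'|_2\leq1$,
\begin{equation}\label{eq:weighted}
\big\||\alpha_s^{f'}(x,\cdot)|_2\,|f'B_r|_2\big\|_2+\Big(\Ex\sum_vY_s(o,v)B_r(v)^2\Big)^{1/2}\leq\eps_s\mathcal Mw(r).
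\end{equation}
If $s\leq r^{1/500}$, then $8Ls^2\leq r^{1/200}$, so $M_{B_r,2}(8Ls^2)\leq\mathcal M(8Ls^2)^6w(r)$. In this case \eqref{eq:weighted} follows from \eqref{eq:qterm}, \eqref{eq:Y} and Lemma~\ref{lem:decoupling}.

For larger $s$ we use H\"older's inequality in the form $\|UX\|_2\leq\|U\|_k\|X\|_2^{1-4/k}\|X\|_4^{4/k}$. By the choice of $k$, it implies that
\begin{equation}\label{eq:product}
\|UX\|_2\leq e^8\|U\|_k\,\beta\qquad\text{if }\|X\|_2\leq\beta,\quad\beta\geq r^{-A}\quad\text{and}\quad\|X\|_4\leq r^A.
\end{equation}
By \eqref{eq:crude}, this applies to $X=B_r$ and to $X=|f'B_r|_2$, with $\beta=2w(r)$. If $s>r^{1/500}$, then $d\leq s^C$ and $4k\leq s^{1/20}$. So \eqref{eq:tilde} and Lemmas~\ref{lem:volume} and \ref{lem:high} give
$$\big\||\tilde\tau_s(o,\cdot)|_2H_s\big\|_{2k}\leq s^{C-A/200}\leq\eps_s.$$
Together with \eqref{eq:CM} and \eqref{eq:product}, this bounds the first term of \eqref{eq:weighted}. For the second term, translation invariance gives $\Ex\sum_vY_s(o,v)B_r(v)^2=\Ex[B_r(o)^2\sum_xY_s(x,o)]$, and
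$$\sum_xY_s(x,o)\leq\sum_{x,v'}\tilde\tau_s(o,x)\tilde\tau_s(x,v')K(v',o)\leq|\tilde\tau_s(o,\cdot)|_2H_s.$$
Applying \eqref{eq:product} once more proves \eqref{eq:weighted}.

\emph{Step 2: shifts.} Let $r\geq d^{1/1000}$, and let $f=K\mu$ with $|\mu|_1\leq n\leq r^{1/100}$. Consider a path from $o$ to $y$, with length in $[r,2r)$, which is open only after the shift. Let $v$ be its last added interior vertex. If the part after $v$ has length at least $r/2$, we argue as in \eqref{eq:Gshift}. Otherwise the part before $v$ has length more than $r/2$, and we also cut it at the vertex $z$ that comes $r/4$ steps before $v$. Let $T$ be the restriction of $\tau^f_{\{r/4\}}$ to $\Lambda_{2r}\times\Lambda_{2r}$. Since $\pi^f_v-\pi_v\leq f(v)$, the second case has probability at most
$$\sum_{z,v}\tau^f_{[r/4,2r)}(o,z)\,T(z,v)f(v)\,\sigma_r(v,y).$$
Taking $\ell^2$ norms in $y$ and applying Cauchy--Schwarz in $z$, we obtain
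\begin{equation}\label{eq:Bshift}
|\tau_r^f(o,\cdot)-\tau_r(o,\cdot)|_2\leq\sum_vq(v)(B_{r/2}+B_r)(v)+H_r|Tf|_2\,(B^f_{r/4}+B^f_{r/2}+B^f_r)(o).
\end{equation}

Split $f$ at height $\lambda:=r^{-A/200}$. As $|f|_{3/2}\leq n$, we have $|f1_{f>\lambda}|_1\leq\lambda^{-1/2}n^{3/2}$ and $|f1_{f\leq\lambda}|_2\leq\lambda^{1/4}n^{3/4}$. Moreover,
$$|Tf|_2\leq\sum_{v:f(v)>\lambda}f(v)B^f_{r/4}(v)+H_r^f\,|f1_{f\leq\lambda}|_2.$$
Since $2k(1+n^2)\leq(r/4)^{1/20}$, we can remove the shift with \eqref{eq:CM} and then apply Lemmas~\ref{lem:volume} and \ref{lem:high}. This gives
$$\big\|H_r|Tf|_2\big\|_k\leq C_Ar^{C-A/800}\leq1/r.$$
Both $W(n,r/2)$ and $W(n,r/4)$ are at most $C_AW(n,r)$. So by \eqref{eq:crude} and \eqref{eq:product}, the last term of \eqref{eq:Bshift} has $L^2$ norm at most $C_Ar^{-1}\mathcal MW(n,r)$. We bound the first term with \eqref{eq:q} and \eqref{eq:weighted}. For both choices (a) and (b) of $N$, the result is
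\begin{equation}\label{eq:final}
\big\||\tau_r^f(o,\cdot)-\tau_r(o,\cdot)|_2\big\|_2\leq C_A\big(|N|-1+|N|d^{-c}\mathcal M\big)w(r)+C_Ar^{-1}\mathcal MW(n,r).
\end{equation}
Choice (a) gives $M_{B_r,2}(n)\leq C_A(1+d^{-c}\mathcal M)W(n,r)$ in the remaining range of $(n,r)$. Hence $\mathcal M\leq C_A(1+d^{-c}\mathcal M)$, and so $\mathcal M\leq C_A$. Choice (b) has $n=L$, $|N|=1$ and $W(n,r)=L^6w(r)$. With it, \eqref{eq:final} bounds the first term in the statement of the lemma.

\emph{Step 3: fluctuations.} If $v$ is pivotal for the event defining $\tau_r(o,y)$, then some path from $o$ to $y$ through $v$, with length in $[r,2r)$, is open apart from $v$. One of its two parts has length at least $r/2$. With $\tau'':=\tau_{r/2}+\tau_r$, Russo's formula and BK give
$$0\leq\frac{\partial\tau_r(o,y)}{\partial\eta_v}\leq L\sum_s\big[\alpha_s(o,v)\tau''(v,y)+\alpha_s(y,v)\tau''(v,o)\big].$$
We apply the Poincar\'e inequality for each $y$ and sum over $y$. By translation invariance, the two terms in the bracket contribute equally. Using Minkowski's inequality, \eqref{eq:Y} and \eqref{eq:weighted}, we get
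$$\Big(\sum_y\mathrm{Var}\,\tau_r(o,y)\Big)^{1/2}\leq CL\sum_s\Big(\Ex\sum_vY_s(o,v)(B_{r/2}+B_r)(v)^2\Big)^{1/2}\leq C_Ad^{-c}w(r).$$
This bounds the second term in the statement of the lemma.
\end{proof}

\end{document}
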